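\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{main}{Main Theorem}
\newtheorem*{corA}{Corollary A}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\wt}{\widetilde}

\title[Holonomy, periods and singular vector fields]{Holonomy, periods and the classification of singular vector fields in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a complete system of invariants for the conjugacy of germs of vector fields with an isolated zero in $(\C^2,0)$, in the analytic and in the formal category. Dicritical components, saddle-nodes and small divisors are allowed. Apart from finitely many constants, the invariants are series in one variable: transition maps together with transition times. We also prove realization theorems. For a generic leading term, the germs correspond bijectively to the conjugacy classes of representations of a free group with prescribed leading part, and the extra moduli of the orbital theory disappear. Finally, a generic degenerate singular point is determined by its leading term and by the marked multipliers and periods of its complex limit cycles.
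\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The classification problem studied by Poincar\'e and Dulac concerns germs
$$X=X_1(x,y)\,\partial_x+X_2(x,y)\,\partial_y$$
with an isolated zero at the origin of $\C^2$. Two germs are \emph{conjugate} if $\phi_*X=\wt X$ for some diffeomorphism $\phi$. They are \emph{orbitally equivalent} if this equality holds up to a unit. The second relation keeps the foliation and forgets the time. Both make sense in the analytic and in the formal category.

For degenerate singular points, most of the theory is orbital. It is organized around Thom's problem: what must be added to the holonomy to obtain a complete invariant? Cerveau and Moussu \cite{CM} treated cusps, and Genzmer \cite{Ge} quasi-homogeneous foliations. In general the holonomy is not enough. Mattei \cite{M} showed that a foliation has
$$\delta=\sum_c\frac{(\nu_c-1)(\nu_c-2)}{2}$$
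moduli which leave the transverse structure unchanged, the $\nu_c$ being the multiplicities met in the reduction of singularities. Mattei and Salem \cite{MS} classified the formal \emph{deformations} with fixed semi-local invariants of a non-dicritical foliation, under a finiteness condition. Invariants which account for the extra moduli were found by Ortiz-Bobadilla, Rosales-Gonz\'alez and Voronin \cite{ORV2} for generic germs, and by Truong Hong Minh \cite{Tr} for non-rational indices.

Less is known about conjugacy. Temporal moduli were described for resonant saddles \cite{VG} and for saddle-nodes \cite{VM,Te}. Complete formal normal forms exist in the nilpotent case \cite{SZ}. \'Ecalle \cite{E} gave formal invariants under a non-degeneracy condition, in the equivalent setting of diffeomorphisms tangent to the identity; see also \cite{AR}. For generic degenerate germs, formal conjugacy implies analytic conjugacy \cite{ORV1}.

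We treat here the conjugacy of all germs. The starting observation is that keeping the time makes the problem more rigid. The number $\delta$ is the dimension of the first cohomology group of the sheaf of vector fields tangent to the reduced foliation. But a tangent field $fX$ preserves $X$ only if $f$ is a first integral. Along the regular part of an invariant divisor the symmetries of $X$ therefore form a locally constant sheaf, and one can hope for a classification by monodromy. We use three kinds of invariants.

\medskip
$\bullet$ \textbf{The principal part.} After reduction, $X$ has an order $m_D\geq0$ and an initial term along each component $D$ of the exceptional divisor $E$. These form the principal part $\cP$, which depends on finitely many parameters. We classify germs \emph{marked} by $\cP$, up to the \emph{strict} conjugacies, those which respect the marking (\ref{ss:marked}). Forgetting the marking amounts to dividing by the finite-dimensional group of automorphisms of $\cP$.

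\medskip
$\bullet$ \textbf{The monodromy.} Let $K$ be $\C\{y\}$ or $\C[[y]]$, according to the category. Let $G_m$ be the group of transformations
\begin{equation}\label{eq:G}
(h,\tau):(y,t)\longmapsto\big(h(y),\,t+\tau(y)\big),\qquad h\in yK^\times,\quad \tau\in y^{-m}K .
\end{equation}
The \emph{leading part} of $(h,\tau)$ consists of $h'(0)$ and the coefficient of $y^{-m}$ in $\tau$. The elements with trivial leading part form a normal subgroup $G_m^+$. The regular part $D^*$ of an invariant component carries a representation
$$\rho_D:\pi_1(D^*)\longrightarrow G_{m_D},\qquad\gamma\longmapsto(h_\gamma,\tau_\gamma),$$
whose leading part is fixed by $\cP$. Here $h_\gamma$ is the holonomy and $\tau_\gamma$ records the time.

\medskip
$\bullet$ \textbf{The junctions.} The remainder of $E$ consists of reduced singular points and dicritical components. A junction is a germ of vector field along one of these sets, with a choice of first integral and time function on each adjacent invariant branch. A \emph{coherent semi-local system} is a collection of representations and junctions whose local monodromies agree (\ref{ss:systems}). The group $\mathcal G=\prod_DG^+_{m_D}$, the product being over the invariant components, acts on these systems.

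\begin{main}
In either category, and for every principal part $\cP$, the strict conjugacy classes of vector fields marked by $\cP$ correspond bijectively to the $\mathcal G$-orbits of coherent semi-local systems.
\end{main}

The second theorem describes the junctions by data in one variable. At each singular point $p$ we single out a first branch of $E$ (\ref{ss:coord}). We denote by $g=(h,\tau)$ the local monodromy on this branch and by $\lambda$ its Camacho--Sad index. As in \cite{MS}, a saddle-node is \emph{tangent} if its weak separatrix lies in $E$.

\begin{main}\leavevmode
\begin{enumerate}
\item If $p$ is neither a corner of $E$ nor a tangent saddle-node, a junction at $p$ is determined by $g$ and, when $\lambda\in\Q_{<0}$, by a polar part $\kappa$.
\item If $p$ is a corner and is not a saddle-node, the junctions with given $g$, if there are any, form a principal homogeneous space under $G_a^+$, where $a$ is the order of the second branch.
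\item In these two cases all admissible values of $g$ and $\kappa$ occur in the formal category, except $h=\mathrm{id}$ when $\lambda=0$. They all occur in the analytic category if $\lambda\notin\R_{\geq0}$.
\item At a tangent saddle-node of Milnor number $k+1$, a junction is determined by $g$, by $2k$ Stokes transformations and by at most $k$ constants, up to the action of $G_a^+$ if $p$ is a corner. Along a dicritical component, it is determined by finitely many constants up to the action of $\mathcal G$.
\end{enumerate}
\end{main}

\noindent Admissibility means that the leading parts are those prescribed by $\cP$ and that $\kappa$ satisfies the linear relation (\ref{eq:kappa}). For a generic leading term the two theorems take the form of a nonlinear Riemann--Hilbert correspondence.

\begin{corA}
Let $X_\nu$ be a homogeneous vector field of degree $\nu\geq2$ with exactly $\nu+1$ invariant lines, whose indices on the exceptional divisor lie outside $\Q\cup\R_{>0}$. In either category the monodromy is a bijection between
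\begin{itemize}
\item the germs $X_\nu+(\text{higher order terms})$, modulo conjugacies tangent to the identity;
\item the $\nu$-tuples of elements of $G_{\nu-1}$ having the same leading parts as the monodromy generators of $X_\nu$, modulo simultaneous conjugation by $G^+_{\nu-1}$.
\end{itemize}
\end{corA}

\noindent Here $\delta=(\nu-1)(\nu-2)/2$. Of these moduli, only the $\nu-2$ cross-ratios of the lines are contained in $X_\nu$. The others, and with them the analytic type of the separatrices, are recovered once the times $\tau_\gamma$ are added to the holonomy.

A fixed point $y\neq0$ of $h_\gamma$ gives a closed loop in a leaf, with multiplier $h'_\gamma(y)$ and period $\tau_\gamma(y)$. The collection of these pairs, indexed by $\gamma$, is the \emph{marked spectrum} (\ref{ss:spec}). We use the following classical kind of genericity conditions.
\begin{enumerate}
\item[(G1)] $X_\nu$ has exactly $\nu+1$ invariant lines, their indices $\lambda_j$ are not real, and the numbers $e^{2\pi i\lambda_j}$ generate a dense subgroup of $\C^*$.
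\item[(G2)] The holonomy group of the exceptional divisor is not solvable and contains an element $y+cy^2+\cdots$ with $c\neq0$.
\end{enumerate}

\begin{main}
Let $X=X_\nu+\cdots$ be analytic and satisfy \emph{(G1)} and \emph{(G2)}. Every analytic germ $\wt X=X_\nu+\cdots$ with the same marked spectrum is analytically conjugate to $X$.
\end{main}

\noindent Equality of the leading terms cannot be omitted, see Remark \ref{rem:sharp}.

Two limits of these results should be stated. We do not determine which values of the invariants occur at tangent saddle-nodes, at analytic saddle-nodes, or along dicritical components. Nor do we solve the conjugacy problem in $G_m$, which contains that of non-linearizable germs in one variable.

The method of cutting and gluing along $E$ comes from Lins Neto \cite{LN} and from \cite{M,MS}, and we borrow from \cite{MS} the transversely formal setting and the term semi-local system. The leading part of $\rho_D$ lifts the monodromy of the affine structure on $D^*$ studied by Guillot and Rebelo \cite{GR}. Proposition \ref{prop:regular} adapts the construction of Ehresmann and Thurston for geometric structures, and is analogous to the period coordinates of flat surfaces \cite{Ve}. The orbital step of Chapter \ref{ch:junctions} is classical \cite{MM,MR1,MR2}. Its temporal step follows the idea of \cite{BL,VG,Te} of reducing to a linear cohomological equation, here with poles along $E$.

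\bigskip
\centerline{\bf Plan of the article}
\medskip

\textbf{Chapter \ref{ch:principal}.} We define principal parts and marked germs.

\textbf{Chapter \ref{ch:gluing}.} We classify germs along the regular part of the divisor and prove Main Theorem 1.

\textbf{Chapter \ref{ch:junctions}.} We prove Main Theorem 2 and Corollary A. We deduce a formal classification of diffeomorphisms tangent to the identity.

\textbf{Chapter \ref{ch:cycles}.} We recover the monodromy from the limit cycles and prove Main Theorem 3.

\section{Principal parts}\label{ch:principal}

Both categories are treated at once. Along a curve $E$ with ideal $I$, the symbol $\cO$ denotes the sheaf of holomorphic germs in the analytic category and its $I$-adic completion in the formal category. Thus, near a smooth point of $E=\{y=0\}$, a formal section is a \emph{transversely formal} series $\sum f_j(x)y^j$, with all the $f_j$ holomorphic on one disc. At a corner it is a formal series which has this property along both branches.

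\subsection{Reduction and initial fields}

Let $X$ have an isolated zero at the origin. A \emph{reduction} of $X$ is a non-trivial composition of point blow-ups $M\to(\C^2,0)$, with exceptional divisor $E$, such that:
\begin{enumerate}
\item the lift of $X$, still denoted by $X$, has no pole and is tangent to $E$;
\item the singular points of the saturated foliation $\cF$ are reduced, that is, one eigenvalue is non-zero and the ratio is not in $\Q_{>0}$;
\item each component of $E$ is either invariant by $\cF$ or everywhere transverse to it, and the transverse, or \emph{dicritical}, components are pairwise disjoint.
\end{enumerate}
Blow up the origin, and then repeatedly all points where (2) or (3) fails. This process stops by Seidenberg's theorem \cite{Se}. Property (1) holds at each stage, because the centres are singular points of $\cF$ or points of non-invariant components, and so are zeros of $X$. Every conjugacy lifts to the canonical reductions obtained in this way.

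Along a component $D=\{y=0\}$ write
$$X=y^m(\alpha\,\partial_x+\beta\,y\partial_y),\qquad(\alpha,\beta)|_D\not\equiv0 .$$
We call $m=m_D\geq0$ the \emph{order} of $D$. The \emph{initial field}
$$X_D=y^m\big(\alpha(x,0)\,\partial_x+\beta(x,0)\,y\partial_y\big)$$
is intrinsically defined on the total space of the normal bundle $N_D$. The component is dicritical exactly when $\alpha(x,0)\equiv0$.

\begin{defi}
The \emph{principal part} $\cP$ of $X$ consists of the curve $E$, the bundles $N_D$, the identifications $N_D|_p=T_pD'$ at the corners $p\in D\cap D'$, the orders $m_D$ and the fields $X_D$.
\end{defi}

The \emph{critical sets} are the singular points of $\cF$ and the dicritical components. They are pairwise disjoint and are determined by $\cP$. For an invariant component $D$, we denote by $D^*$ their complement in $D$. An \emph{end} is a puncture of some $D^*$. Each end is adjacent to one critical set.

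\subsection{Marked germs}\label{ss:marked}

Fix a reference field $X^0$ and a reduction of it, with principal part $\cP$ and divisor $E$.

\begin{defi}
A \emph{marked germ} along an open set $U\subset E$ consists of a germ of smooth surface along a normal crossing curve, a vector field tangent to this curve and vanishing on no other curve, and an isomorphism of its principal part with $\cP|_U$. A conjugacy of marked germs is \emph{strict} if it respects these isomorphisms. A \emph{vector field marked by $\cP$} is a germ at the origin of $\C^2$ with a reduction which is a marked germ along $E$.
\end{defi}

Local coordinates of the reference surface lift to any marked germ. At a smooth point of $E$, where $I=(y)$, the lift is unique up to the changes $x\mapsto x+I$, $y\mapsto y(1+I)$. At a corner, where $I=(xy)$, it is unique up to $x\mapsto x(1+I)$, $y\mapsto y(1+I)$. We call these changes strict too. In such coordinates the field is
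$$y^b(\alpha\,\partial_x+\beta\,y\partial_y),\qquad\text{respectively}\qquad x^ay^b(\alpha\,x\partial_x+\beta\,y\partial_y),$$
and the marking says that $\alpha$ and $\beta$ agree with those of $X^0$ modulo $I$. In particular a marked germ has properties (2) and (3), with the same critical sets as $X^0$.

Two vector fields are conjugate if and only if their canonical reductions admit markings by the same $\cP$ for which they are strictly conjugate.

\section{Monodromy and gluing}\label{ch:gluing}

\subsection{Frames}

Let $D$ be an invariant component of order $m$.

\begin{defi}
A \emph{frame} at a point of $D^*$ is a pair $(H,t)$, where $H$ is a reduced equation of $D$, $t\in H^{-m}\cO$, and
$$X(H)=0,\qquad X(t)=1 .$$
\end{defi}

If we put $z=H^mt$, then $(z,H)$ is a system of coordinates in which $X=H^m\partial_z$. Frames exist: choose a first integral $H$ and rectify the non-vanishing field $H^{-m}X$. Any other frame is
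$$g\cdot(H,t)=\big(h(H),\,t+\tau(H)\big)$$
for a unique $g=(h,\tau)\in G_m$. In the coordinates $(z,H)$ this change is the germ along $\C\times\{0\}$
\begin{equation}\label{eq:action}
(z,y)\longmapsto\Big(\big(h(y)/y\big)^m\big(z+y^m\tau(y)\big),\ h(y)\Big).
\end{equation}
Its restriction to $y=0$ is an affine map, determined by the leading part of $g$.

It follows that frames can be continued along every path of $D^*$. Continuation along a loop $\gamma$ replaces a frame by $\rho(\gamma)\cdot(H,t)$, and $\rho$ is a homomorphism, the \emph{monodromy}. If $\rho(\gamma)=(h_\gamma,\tau_\gamma)$, then $h_\gamma$ is the holonomy of $\gamma^{-1}$. In the analytic category, if $h_\gamma(y)=y$, the lift of $\gamma$ to the leaf $H=y$ is closed and is travelled in time $\tau_\gamma(y)$.

Fix a base point on each $D^*$ and a frame of $X^0$ at this point, with monodromy $\rho_D^0$. A frame of a marked germ at the base point is \emph{normalized} if $z$ modulo $I$ and $H$ modulo $I^2$ agree, through the marking, with those of the reference frame. The normalized frames form one orbit of $G_m^+$. Their monodromies have the same leading part as $\rho^0_D$. We call a representation with this property \emph{admissible}.

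\subsection{Germs along the regular part}

\begin{prop}\label{prop:regular}\leavevmode
\begin{enumerate}
\item Two marked germs along $D^*$, with normalized frames having the same monodromy, are related by a unique strict conjugacy which matches the frames.
\item Every admissible representation $\rho:\pi_1(D^*)\to G_m$ is the monodromy of a normalized frame of a marked germ.
\end{enumerate}
The same holds on any connected open subset of $D^*$.
\end{prop}

\begin{proof}
(1) The map $(\wt z,\wt H)^{-1}\circ(z,H)$ is a local conjugacy, and it is strict because the frames are normalized. It continues along all paths and remains strict. It is single-valued since the monodromies agree. It is unique since $(z,H)$ are coordinates.

(2) Let $\mathcal D$ be the universal cover of $D^*$. The reference frame gives a local biholomorphism $z:\mathcal D\to\C$. On $\mathcal D\times(\C,0)$ use the local coordinates $(z,y)$ and the field $y^m\partial_z$. Let $\gamma$ be a deck transformation. By admissibility, $z\circ\gamma$ is the image of $z$ under the affine map induced by $\rho(\gamma)$. Hence there is a unique germ of automorphism $\Phi_\gamma$ along $\mathcal D\times\{0\}$ which extends $\gamma$ and is given in the local coordinates by (\ref{eq:action}) with $g=\rho(\gamma)$. It preserves $y^m\partial_z$.

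By uniqueness the $\Phi_\gamma$ form an action of $\pi_1(D^*)$, and the quotient is a germ along $D^*$. Its normal bundle and its initial field depend only on $z$ and on the leading part of $\rho$, so they are those of $X^0$. The frame $(y,z/y^m)$ is normalized and has monodromy $\rho$.
\end{proof}

\subsection{Semi-local systems}\label{ss:systems}

For each end $e$ of $D^*$, fix a path from the base point which tends radially to the puncture. It determines a positively oriented peripheral loop $\gamma_e$. Continuing the reference frame along this path, we obtain the notion of a normalized frame at the end $e$.

\begin{defi}
A \emph{junction} at a critical set $\Sigma$ is a marked germ along a neighbourhood of $\Sigma$, with a normalized frame at each adjacent end. Two junctions are identified if a germ of strict conjugacy along $\Sigma$ matches their frames.
\end{defi}

A junction has a monodromy $g_e$ at each end. This element is \emph{admissible}, in the sense that its leading part is that of $\rho_D^0(\gamma_e)$.

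\begin{defi}
A \emph{coherent semi-local system} consists of an admissible representation $\rho_D$ for each invariant component and a junction for each critical set, such that $g_e=\rho_D(\gamma_e)$ for every end $e$ of every $D^*$. The factor $G^+_{m_D}$ of $\mathcal G$ acts by conjugating $\rho_D$ and by changing the frames at all ends of $D^*$.
\end{defi}

A marked vector field, with a choice of normalized frames at the base points, defines such a system. Its $\mathcal G$-orbit depends only on the strict conjugacy class.

The following lemma is a standard consequence of Grauert's method \cite{Gr}; compare \cite[\S1.4]{MS}.

\begin{lemm}\label{lem:contract}
Let $S$ be a germ of smooth surface along $E$, analytic or formal, with the same self-intersection numbers as the reference surface. Then $S$ is isomorphic to the neighbourhood of the exceptional divisor of a composition of blow-ups of $(\C^2,0)$.
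\end{lemm}

\begin{proof}
In the analytic case, contract the components in the same order as for the reference surface.

In the formal case, the intersection form is negative definite, so there is an effective divisor $Z$ with support $E$ such that $Z\cdot D<0$ for all components $D$. The bundle $\cO(-Z)|_Z$ is ample. Hence $H^1(Z,T_S(-nZ)|_Z)=0$ for $n\geq n_0$. Cover $E$ by small coordinate neighbourhoods of finitely many points and by punctured components, without triple intersections. These sets are Stein, and over each of them $S$ is the completion of an analytic surface. Truncating the transition maps at a high order gives an analytic surface with the same infinitesimal neighbourhood $nZ$ as $S$, for some $n>n_0$. The obstructions to extending this isomorphism to higher orders lie in the groups above. So $S$ is the completion of an analytic surface, to which the first case applies.
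\end{proof}

\begin{proof}[Proof of Main Theorem 1]
Suppose that two marked fields have systems in the same orbit. After changing the frames, the systems are equal. Proposition \ref{prop:regular} gives a strict conjugacy along each $D^*$, and equality of the junctions gives one along each critical set. On the punctured disc of an end both conjugacies match the frames, so they coincide. We obtain a strict conjugacy along $E$. It descends to $(\C^2,0)$, because the ring of global functions along $E$ is $\C\{x,y\}$ or $\C[[x,y]]$, by Hartogs' theorem or by the theorem on formal functions.

Conversely, take a coherent system. Realize each $\rho_D$ by Proposition \ref{prop:regular}(2), and choose a representative of each junction. By coherence and Proposition \ref{prop:regular}(1), the two germs which lie over the punctured disc of an end are identified by a strict conjugacy matching the frames. There are no triple intersections, so the pieces glue to a marked germ along $E$. Its normal bundles are those of $\cP$, and Lemma \ref{lem:contract} applies. The glued vector field is a derivation of the ring of global functions, hence comes from a vector field on $(\C^2,0)$. This field vanishes at the origin because its lift is tangent to $E$. The zero is isolated because the lift vanishes on no curve outside $E$. Its semi-local system is the given one.
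\end{proof}

\section{Description of the junctions}\label{ch:junctions}

\subsection{Adapted coordinates}\label{ss:coord}

Let $p$ be a singular point. The \emph{first branch} of $E$ at $p$ will be $\{y=0\}$, of order $b$ and index $\lambda$. If $p$ is not a corner we put $a=0$. If it is a corner, the second branch is $\{x=0\}$, of order $a$. At a tangent saddle-node the first branch is the weak separatrix. At any other corner we order the branches so that
\begin{equation}\label{eq:order}
b=0,\qquad\text{or}\qquad a\geq1\ \text{ and }\ \big(\lambda\notin\Q\ \text{ or }\ b|\lambda|\leq a\big).
\end{equation}
This is possible because exchanging the branches replaces $(a,b,\lambda)$ by $(b,a,1/\lambda)$. We put
$$\cL=x^{-a}y^{-b}I,\qquad n=\begin{cases}a-1&\text{at a corner,}\\0&\text{otherwise.}\end{cases}$$
Thus $\cL=x^{-n}y^{1-b}\cO$.

\begin{lemm}
For suitable reference coordinates, every marked germ at $p$ can be written, after a strict transversely formal change, as
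\begin{equation}\label{eq:adapted}
\eta^{-1}V,\qquad V=x^{k+1}\partial_x+yA(x,y)\,\partial_y,
\end{equation}
where $x^ay^b\eta$ is a unit. The classes of $A$ modulo $I$ and of $\eta$ modulo $\cL$ depend only on $\cP$. At a tangent saddle-node, $k\geq1$ and $A(0,0)\neq0$. Otherwise $k=0$ and $A\equiv\lambda$ modulo $I$. In the analytic category the change converges, except possibly when $k=0$ and $\lambda=0$.
\end{lemm}

\begin{proof}
If $p$ is not a corner, straighten the formal separatrix transverse to $E$ by a strict change $x\mapsto x-s(y)$. This separatrix converges unless it is the weak one of a saddle-node. In all cases both axes are now invariant.

If $k=0$, factor out the coefficient of $x\partial_x$. For the reference field, we obtain $A(x,0)=\lambda$ by multiplying $y$ by a unit in $x$. At a corner we then obtain $A(0,y)=\lambda$ by linearizing $yA(0,y)\partial_y$.

If $k\geq1$, the field divided by $x^ay^b$ is $(x^{k+1}\alpha_0(x)+x^iyB)\partial_x+\beta y\partial_y$, with $\alpha_0,\beta$ units and $i\geq1$. Let $\theta(y)$ be the primitive of $-B(0,y)/\beta(0,y)$ which vanishes at $0$. The change $x\mapsto xe^{\theta}$ if $i=1$, or $x\mapsto x+x^i\theta$ if $i\geq2$, increases $i$. We continue until $i=k+2$, and then factor out the coefficient of $x^{k+1}\partial_x$, which is congruent to $\alpha_0$ modulo $xy$. The only non-strict step is $i=1$ at a corner. Once it has been made for the reference field, every marked germ already has $i\geq2$.
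\end{proof}

\subsection{Comparison of two junctions}

We shall use the following facts. Let $v$ be holomorphic on a punctured disc $\Delta^*$, let $j,r\in\Z$ with $r\geq-1$, and suppose that
\begin{equation}\label{eq:ode}
x^{k+1}v'+jA(x,0)\,v\in x^{-r}\cO(\Delta).
\end{equation}
\begin{enumerate}
\item[(F1)] If $k=0$, then $v\in x^{-r}\cO(\Delta)$ unless $j\lambda$ is an integer greater than $r$.
\item[(F2)] If $k\geq1$ and $v$ is meromorphic, then $v\in x^{-r}\cO(\Delta)$ for $j\neq0$, and $v\in x^{-r-k}\cO(\Delta)$ for $j=0$.
\end{enumerate}
Both are read on the Laurent series of $v$.

Take two marked germs $\eta^{-1}V$ and $\wt\eta^{-1}\wt V$, with normalized frames $(H,t)$ and $(\wt H,\wt t\,)$ at the first end, and assume that \emph{the two monodromies are equal}. Proposition \ref{prop:regular} gives a strict conjugacy $\phi$ along $\Delta^*$ which matches the frames. The question is whether $\phi$ extends to $p$. Define $\Psi=(x,\psi)$ and $f$ by
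$$\wt H\circ\Psi=H,\qquad f=t-\wt t\circ\Psi .$$
They are single-valued along $\Delta^*$. Since the frames are normalized,
$$\psi=y+\sum_{j\geq2}\psi_j(x)y^j,\qquad f=\sum_{j>-b}f_j(x)y^j .$$

\begin{lemm}\label{lem:compare}
Assume that $k=0$, or that all the $\psi_j$ are meromorphic at $0$.
\begin{enumerate}
\item The $\psi_j$ are holomorphic on $\Delta$, the change $\Psi$ is strict, and $Vf\in\cL$.
\item If $f_i\in x^{-n}\cO(\Delta)$ for all $i<j$, then $f_j$ satisfies \emph{(\ref{eq:ode})} with $r=n$.
\item If $f_j\in x^{-n}\cO(\Delta)$ for all $j$, then $\phi$ extends to a strict conjugacy at $p$ in the given category. The converse holds if $k\geq1$.
\end{enumerate}
\end{lemm}

\begin{proof}
We first work with transversely formal series along $\{y=0\}$.

(1) We have $\Psi_*V=\wt V$, that is, $V\psi=\psi\,\wt A(x,\psi)$. Therefore $x^{k+1}\psi_j'+(j-1)A(x,0)\psi_j$ is a polynomial in $\psi_2,\dots,\psi_{j-1}$ with holomorphic coefficients. By induction $\psi_j$ is holomorphic: use (F1) and $\lambda\notin\Q_{>0}$ if $k=0$, and (F2) if $k\geq1$. At a corner, $\psi(0,y)$ is tangent to the identity and preserves $yA(0,y)\partial_y$, with $A(0,0)\neq0$. Hence $\psi(0,y)=y$. So $\Psi$ is strict, and $Vf=\eta-\wt\eta\circ\Psi\in\cL$.

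(2) Take the coefficient of $y^j$ in $Vf$.

(3) Pull back the second germ by $\Psi$, so that $\wt V=V$ and $\wt H=H$. The map $\phi$ preserves $H$ and fixes $\Delta^*$ pointwise. It is therefore the flow of $V$ at a variable time $\theta(x,y)$ divisible by $y$, and
$$f=\wt t\circ\phi-\wt t=\int_0^\theta\wt\eta\circ\exp(sV)\,ds .$$
Since $V$ is tangent to both axes, this reads
\begin{equation}\label{eq:theta}
x^ay^bf=\theta\cdot U(x,y,\theta),
\end{equation}
where $U$ is a unit defined over the whole disc $\Delta$. By the implicit function theorem, $\theta\in I$ if and only if $f\in\cL$. If $\theta\in I$, then $\phi$ extends and is strict. When $k\geq1$ we have $A(0,0)\neq0$, so $(y\circ\phi)/y-1$ is also the product of $\theta$ by a unit in $(x,y,\theta)$. This gives the converse.

It remains to see that the extension belongs to the given category. In the analytic category, expand $\phi$ in powers of $y$ in the original analytic coordinates. The coefficients are holomorphic on $\Delta$ and grow at most geometrically on a circle, because $\phi$ converges along $\Delta^*$. The maximum principle gives convergence at $p$.

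In the formal category there is something to prove only at a corner. Expand $\psi$, and then $f$, in powers of $x$. Each coefficient is a formal solution of a linear equation in $y$ with leading term $yA(0,y)\,d/dy$, whose right side depends on the previous coefficients. This equation is Fuchsian, and has no other singular point in a fixed disc. By induction all coefficients converge on this disc. So $\psi$ and $f$, and hence $\theta$ and $\phi$, are transversely formal along both branches.
\end{proof}

\subsection{Points which are not tangent saddle-nodes}

Here $k=0$. By Lemma \ref{lem:compare} and (F1), an obstruction to extending $\phi$ can only come from an integer $j$ such that
\begin{equation}\label{eq:bad}
j>-b,\qquad j\lambda\in\Z,\qquad j\lambda>n .
\end{equation}

\begin{lemm}\label{lem:bad}
At a corner, \emph{(\ref{eq:bad})} has no solution. At another point it has solutions only if $\lambda\in\Q_{<0}$, and these satisfy $j<0$.
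\end{lemm}

\begin{proof}
At a corner, $\lambda\notin\Q_{\geq0}$ and the last inequality is $j\lambda\geq a$. If $b=0$ then $j\geq1$, and this is impossible. Otherwise $a\geq1$ by (\ref{eq:order}), so $\lambda$ must be rational and negative. But then $j\lambda<b|\lambda|\leq a$. At another point the inequality is $j\lambda\geq1$, and $\lambda\notin\Q_{>0}$.
\end{proof}

Suppose that $p$ is not a corner and that $\lambda\in\Q_{<0}$. For $j<0$ the operator $x\,d/dx+j\lambda$ is bijective on $\cO(\Delta)$. Hence there is a unique $T\in y^{-b}\cO/\cO$ such that $VT\equiv\eta$ modulo $\cO$. This condition is intrinsic, since it reads $X(T)-1\in I^b$. Along the end, $T-t$ is a first integral modulo $\cO$. Thus
$$T-t\equiv\kappa(H)\pmod{\cO}\qquad\text{for a unique }\kappa\in y^{-b}K/K .$$
One may think of $\kappa$ as the polar part of the time needed to reach $p$. Its coefficient of $y^{-b}$ is fixed by $\cP$. Since $T$ is single-valued,
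\begin{equation}\label{eq:kappa}
\kappa\circ h-\kappa+\tau\in K .
\end{equation}
We call $\kappa$ \emph{admissible} for $g=(h,\tau)$ if it satisfies these two conditions.

\begin{proof}[Proof of Main Theorem 2, (1) and (2)]
Consider two junctions with the same $g$, and with the same $\kappa$ when this is defined. In the latter case $f\equiv T-\wt T\circ\Psi$ modulo $\cO$, so $f_j$ is holomorphic for $j<0$. By Lemma \ref{lem:bad}, (F1) and induction, $f_j\in x^{-n}\cO(\Delta)$ for every $j$. So $\phi$ extends to $p$. This proves (1). At a corner it shows that the two junctions differ only by their second frames, that is, by an element of $G_a^+$. This element is unique, because a strict automorphism which fixes the first frame is the identity.
\end{proof}

\subsection{The realization theorem}

The following statement contains part (3) of Main Theorem 2.

\begin{theo}
Let $k=0$. Let $g=(h,\tau)$ be admissible, and let $\kappa$ be admissible for $g$ when it is defined. These data come from a junction in each of the following cases:
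\begin{enumerate}
\item the category is formal, and $h\neq\mathrm{id}$ if $\lambda=0$;
\item the category is analytic and $\lambda\notin\R_{\geq0}$;
\item the category is analytic, $\lambda>0$, $h$ is linearizable, and $\tau=c\circ h-c+\mathrm{const}$ for a meromorphic germ $c$.
\end{enumerate}
For analytic junctions with $\lambda>0$, the conditions in \emph{(3)} are also necessary.
\end{theo}

\begin{proof}
For the last assertion, linearize $V$ by Poincar\'e's theorem. The numbers $i+\lambda j$, with $i\geq-a$, $j\geq-b$ and $(i,j)\neq(0,0)$, are bounded away from zero. Termwise integration of $\eta$ gives a time function which is the sum of a meromorphic function and a multiple of $\log x$. The conditions follow.

\smallskip
$\bullet$ \emph{First step: the foliation.} There is a field $V$ as in (\ref{eq:adapted}), with an isolated zero, which has a first integral $H$ of monodromy $h$. If $h$ is linearizable and $\lambda\neq0$, take $V$ linear. For $\lambda<0$ we use the theorem of P\'erez-Marco and Yoccoz \cite{PY}, proved earlier for rational $\lambda$ in \cite{MR2}: every analytic germ with multiplier $e^{2\pi i\lambda}$ is conjugate to the holonomy of a saddle of index $\lambda$. It also covers the formal case, since every formal diffeomorphism in one variable is formally conjugate to an analytic one. For $\lambda=0$, in the formal category, take $V=x\partial_x+v(y)\partial_y$ with $h=\exp(-2\pi i\,v\partial_y)$.

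Rescale $y$ so that $H$ is normalized, and take for $\eta$ that of the reference field. Then $\eta^{-1}V$ is a marked germ. Complete $H$ to a normalized frame $(H,t)$, with monodromy $(h,\tau_0)$. If $\kappa$ is prescribed, add to $t$ a polar function of $H$ of order greater than $-b$, so that $\kappa$ takes the prescribed value. Then $\tau_1=\tau-\tau_0$ lies in $y^{1-b}K$. If $\kappa$ is prescribed, it also lies in $K$, by (\ref{eq:kappa}).

It now suffices to find $t_1\in y^{1-b}\cO$ along the end such that
\begin{equation}\label{eq:goal}
\eta_1:=Vt_1\in\cL,\qquad\text{one turn around $p$ adds $\tau_1(H)$ to $t_1$},
\end{equation}
with $t_1$ free of poles if $\kappa$ is prescribed. Indeed, $(\eta+\eta_1)^{-1}V$ with the frame $(H,t+t_1)$, and any normalized second frame at a corner, is then the required junction. This problem is linear in $\tau_1$.

\smallskip
$\bullet$ \emph{Second step: elementary solutions.} Let $j>-b$, with $j\geq0$ if $\kappa$ is prescribed. If $j\lambda\notin\Z$, take $t_1=H^j$ and $\eta_1=0$. If $j\lambda\in\Z$, take $\eta_1=x^{-j\lambda}y^j$, which lies in $\cL$ by Lemma \ref{lem:bad}, and $t_1=\eta_1\log x+O(y^{j+1})$. In both cases we solve (\ref{eq:goal}) for a series $\tau_1$ of order exactly $j$.

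An infinite combination of these solutions proves (1). At a corner the resulting $\eta_1$ contains finitely many monomials of each degree in $x$, so it is transversely formal along both branches.

\smallskip
$\bullet$ \emph{Third step: the analytic case with $\lambda\notin\R_{\leq0}$.} Here $\tau_1=c\circ h-c+c_0$ with $c_0$ constant. For non-real $\lambda$ this follows by termwise division in a coordinate which linearizes $h$. For $\lambda>0$ it follows from the hypothesis on $\tau$ and from the necessity of the same condition for $\tau_0$. In the linearizing coordinate we see that $c$ can be taken in $y^{1-b}K$, and that $c_0=0$ if $b=0$. Take $t_1=c(H)+c_0\log x/(2\pi i)$.

\smallskip
$\bullet$ \emph{Fourth step: the analytic case with $\lambda<0$.} By finitely many elementary solutions we reduce to $\tau_1=O(y^N)$, with $N|\lambda|\geq2$. In the first step we may linearize $yA(0,y)\partial_y$, so that $A=\lambda+xyA_1$. Along the leaves, $d\log(yx^{-\lambda})=yA_1\,dx$. For small $|y|$ a leaf can thus be followed radially outwards, up to a fixed circle $|x|=r$. So $H$ is defined for $0<|x|\leq r$, $|y|<\varepsilon$ and bounded $\arg x$, and
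$$|H|\leq C\,|y|\,|x|^{|\lambda|}.$$
For $0<\arg x<2\pi$ and $|x|<r/2$, put
$$t_1(x,y)=-\frac{x}{2\pi i}\int_0^r\frac{\tau_1(H(\xi,y))}{\xi\,(\xi-x)}\,d\xi .$$
The numerator is $O(|y||\xi|^2)$. Deforming the path of integration, we see that $t_1$ extends to a sector of opening greater than $2\pi$, that it is $O(|xy|)$ there, and that one turn adds $\tau_1(H)$ to it. Hence $Vt_1$ is single-valued. It is $O(|xy|)$ by Cauchy's estimates. It therefore lies in $xy\,\cO\subset\cL$.
\end{proof}

\subsection{Tangent saddle-nodes}

Let $k\geq1$ and put $e(x)=\exp\big(-\int A(x,0)\,x^{-k-1}dx\big)$. Cover $\Delta^*$ by the $2k$ sectors $S_l$ of opening $3\pi/(2k)$ bisected by the rays on which $A(0,0)x^{-k}$ is imaginary. Fix determinations of $e$ and of the frame on each of them. A function on $S_l$ is \emph{moderate} if it has polynomial growth at $0$ on closed subsectors. A series in $y$ is moderate if each of its coefficients is.

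For $j\neq0$ the operator in (\ref{eq:ode}) is bijective on moderate functions on $S_l$. Indeed, the homogeneous solution $e^j$ is exponentially large in part of $S_l$. Variation of constants, starting from $0$ in that part and following paths on which the real part of $jA(0,0)x^{-k}$ does not increase, gives a moderate solution; this is the classical sectorial existence theorem \cite{W}. For $j=0$ the operator is onto and its kernel is $\C$.

By induction on the powers of $y$, there is therefore a transversely formal frame $(H_l,t_l)$ on $S_l$ such that $H_l/e=y+\cdots$ and $t_l$ are moderate. It is unique up to adding a constant to $t_l$. Write
$$(H_l,t_l)=s_l\cdot(H,t),$$
with $s_l$ in the formal group $G_b$. We call the $s_l$, taken modulo constant translations of time, the \emph{Stokes transformations}. A strict change of coordinates preserves moderate series and multiplies $e$ by a moderate series $1+O(y)$. So the $s_l$ are invariants of the junction. Their first components encode the invariants of Martinet and Ramis \cite{MR1}.

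\begin{prop}
The marked germs at $p$, equipped with a normalized first frame, which have given $g$ and given Stokes transformations are classified by an injection into $\C^k$.
\end{prop}

\begin{proof}
For two such germs we have $\wt H_l\circ\Psi=H_l$, so $\psi$ is moderate on each sector. Its coefficients are thus meromorphic, and Lemma \ref{lem:compare} applies. Likewise $f=t_l-\wt t_l\circ\Psi+\mathrm{const}$ has meromorphic coefficients. By (F2), $f_j\in x^{-n}\cO(\Delta)$ for $j<0$, and $f_0$ defines a class in
$$x^{-n-k}\cO(\Delta)/x^{-n}\cO(\Delta)\simeq\C^k .$$
If this class vanishes, (F2) gives $f_j\in x^{-n}\cO(\Delta)$ for all $j$. By Lemma \ref{lem:compare}(3), the class vanishes if and only if $\phi$ extends. Now fix one germ and pull all the others back to its foliation by the maps $\Psi$. The functions $f$ become differences of time functions, so their classes add. The class relative to the fixed germ is the required injection.
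\end{proof}

At a corner, the choice of the second frame again gives a free action of $G_a^+$.

\subsection{Dicritical components}

Let $D$ be dicritical of order $m$, and let it meet invariant components of orders $a_i$ at the points $p_i$. Extending a coordinate $x$ of $D$ so that it is constant on the leaves, we write every marked germ locally as $\eta^{-1}y\partial_y$. Here $x^ay^m\eta$ is a unit, with $a=a_i$ at $p_i$ and $a=0$ elsewhere. The marking fixes $\eta$ modulo $\cL=x^{-a}y^{-m}I$.

The coefficient of $y^0$ in $\eta$ is the residue of the time form on the leaf. It is an intrinsic function on $D$, which lies in the finite-dimensional space $H^0(D,\cO_D(\sum a_ip_i))$.

\begin{prop}
The marked germs along $D$ with a given residue are classified by an injection into $H^1(D,\mathcal T)$, where $\mathcal T=\cO_D(\sum(a_i-1)p_i)$ if $m\geq1$, and $\mathcal T=0$ if $m=0$.
\end{prop}

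\begin{proof}
A local strict conjugacy preserves each leaf, so it is the flow of $y\partial_y$ at a time $\theta\in I$. By (\ref{eq:theta}), these conjugacies correspond to the solutions $f\in\cL$ of $y\partial_yf=\eta-\wt\eta$. Such solutions exist when the residues agree. The strict automorphisms correspond to the $f\in\cL$ which do not depend on $y$, and composition corresponds to addition. They form the sheaf $\mathcal T$. The germs locally isomorphic to a given one thus have a class in $H^1(D,\mathcal T)$, which determines them.
\end{proof}

The last two propositions give part (4), and complete the proof of Main Theorem 2.

\subsection{Consequences}

Assume that $\cP$ has no dicritical component and no tangent saddle-node. In the analytic category, assume also that no index lies in $\R_{\geq0}$. For each corner $p$ and each admissible $g$, choose a junction with first monodromy $g$, and let $R_p(g)$ be its second monodromy. The map $R_p$ depends only on $\cP$ near $p$ and on these choices. It plays the role of the Dulac correspondence. Main Theorems 1 and 2 give the following description.

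\begin{coro}
Under these assumptions, the strict conjugacy classes are the $\mathcal G$-orbits of the collections formed by:
\begin{itemize}
\item an admissible representation $\rho_D$ for each component, whose holonomy is non-trivial around each point of index $0$;
\item an admissible $\kappa_p$ at each non-corner point with index in $\Q_{<0}$;
\item an element $k_p\in G^+_{m_{D'}}$ at each corner $p$, with first end $e$ on $D$ and second end $e'$ on $D'$, such that
$$\rho_{D'}(\gamma_{e'})=k_p\,R_p\big(\rho_D(\gamma_e)\big)\,k_p^{-1}.$$
\end{itemize}
\end{coro}

\begin{proof}[Proof of Corollary A]
One blow-up is a reduction. The divisor $D$ has order $\nu-1$, and $\pi_1(D^*)$ is free of rank $\nu$. The total space of $N_D$ is the blow-up of $\C^2$, on which the initial field is $X_\nu$, and the isomorphisms of this bundle come from linear maps of $\C^2$. So marked fields modulo strict conjugacy are the same as germs $X_\nu+\cdots$ modulo conjugacies tangent to the identity. There are no corners and no polar parts, and the preceding corollary applies.
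\end{proof}

In particular, a formal germ as in Corollary A is formally conjugate to an analytic one if and only if its monodromy is formally conjugate to a convergent representation.

\begin{coro}
The formal invariants of Main Theorems 1 and 2, applied to the infinitesimal generator, classify up to formal conjugacy all diffeomorphisms of $(\C^2,0)$ tangent to the identity with an isolated fixed point.
\end{coro}

\begin{proof}
The exponential is a bijection from formal vector fields of multiplicity at least $2$ to formal diffeomorphisms tangent to the identity. It commutes with conjugation and takes the ideal of zeros to the ideal of fixed points.
\end{proof}

\section{Limit cycles}\label{ch:cycles}

In this chapter $X$ and $\wt X$ are analytic and have the same leading term $X_\nu$, and $X$ satisfies (G1) and (G2). We put $m=\nu-1$. The group $\Gamma=\pi_1(D^*)$ is free on peripheral loops $\gamma_1,\dots,\gamma_\nu$. The two monodromies $\rho$ and $\wt\rho$ have the same linear part $\mu(\gamma)=h'_\gamma(0)$, and $\mu(\Gamma)$ is dense in $\C^*$.

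\subsection{The marked spectrum}\label{ss:spec}

Let $w$ be a word in the $\gamma_j^{\pm1}$. An \emph{$\varepsilon$-cycle} of type $w$ is a point $y\neq0$ whose successive images under the letters of $w$ stay in the disc $|y|<\varepsilon$, and which satisfies $h_w(y)=y$ and $h_w'(y)\neq1$. It represents a complex limit cycle lying over $w$. Put
$$\operatorname{Sp}_\varepsilon(X,w)=\big\{\big(h'_w(y),\tau_w(y)\big)\ :\ y\text{ is an $\varepsilon$-cycle of type }w\big\}.$$

\begin{defi}
The germs $X$ and $\wt X$ have \emph{the same marked spectrum} if for every small $\varepsilon>0$ there is $\varepsilon'>0$ such that, for all words $w$,
$$\operatorname{Sp}_{\varepsilon'}(X,w)\subset\operatorname{Sp}_\varepsilon(\wt X,w),\qquad\operatorname{Sp}_{\varepsilon'}(\wt X,w)\subset\operatorname{Sp}_\varepsilon(X,w).$$
\end{defi}

This condition does not depend on the frames. It holds for germs conjugate by a map tangent to the identity. We assume it from now on, and we shall show that $\rho$ and $\wt\rho$ are conjugate in $G_m$.

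Choose $\ell=\gamma_1^{\pm1}$ so that $q=\mu(\ell)$ satisfies $|q|<1$. Changing both frames by elements of $G_m$, we may assume that $h_\ell(y)=\wt h_\ell(y)=qy$, and that $\tau_\ell$ and $\wt\tau_\ell$ are constant. For a word $v$ put $v[n]=\ell^{-n}v\ell^n$. We use the approximation by linear maps which underlies Ilyashenko's rigidity theorem, see \cite[\S6]{IY}:
$$h_{v[n]}(y)=q^{-n}h_v(q^ny)\longrightarrow\mu(v)\,y$$
uniformly on discs, and similarly for $\wt h_{v[n]}$. Moreover, if $\mu(v)$ is close to $1$ and $n$ is large, the successive images of $y$ under the letters of $v[n]$ have modulus at most $2|y|$.

\subsection{The multipliers determine the holonomy}

\begin{lemm}\label{lem:scale}
If $h_\gamma$ is tangent to the identity and is not the identity, there is $\beta\in\C^*$ such that $\wt h_\gamma(\beta y)=\beta h_\gamma(y)$.
\end{lemm}

\begin{proof}
Write $h_\gamma=ye^{u}$ and $\wt h_\gamma=ye^{\wt u}$, with $u(0)=\wt u(0)=0$. Choose $\varepsilon$ so that $u$ and $\wt u$ are defined and small on $|y|\leq\varepsilon$, and so that $\wt u$, unless it is identically zero, vanishes there only at $0$.

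Let $y_0\neq0$ be small. Then $u(y_0)\neq0$, $u'(y_0)\neq0$ and $h'_\gamma(y_0)\neq1$. Put $c=y_0/h_\gamma(y_0)$. The map $c\,h_\gamma$ fixes $y_0$ with multiplier $1+y_0u'(y_0)\neq1$. Choose words $v_i$ with $\mu(v_i)\to c$, and then integers $n_i$ so large that the two holonomies of $w_i=v_i[n_i]\gamma$ converge to $c\,h_\gamma$ and $c\,\wt h_\gamma$. By Hurwitz's theorem, $X$ has $\varepsilon'$-cycles of type $w_i$ which tend to $y_0$.

So $\wt X$ has $\varepsilon$-cycles of type $w_i$ with the same multipliers. A limit point $\wt y_0$ of these satisfies
$$c\,\wt h_\gamma(\wt y_0)=\wt y_0,\qquad\wt h'_\gamma(\wt y_0)=h'_\gamma(y_0)\neq1 .$$
The second equality shows that $\wt y_0\neq0$. Hence $(y_0,\wt y_0)$ lies in the analytic set
$$u(y)=\wt u(\wt y),\qquad y\,u'(y)=\wt y\,\wt u'(\wt y).$$
In particular $\wt u\not\equiv0$, and $\wt y_0\to0$ as $y_0\to0$. This set therefore contains a germ of curve through the origin, different from the axes. On this curve, divide the differential of the first equation by the second equation. We obtain $dy/y=d\wt y/\wt y$. So $\wt y=\beta y$ on the curve, and $\wt u(\beta y)=u(y)$.
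\end{proof}

\begin{prop}
After multiplying $\wt H$ by a constant, $\wt h_\gamma=h_\gamma$ for all $\gamma\in\Gamma$.
\end{prop}

\begin{proof}
By (G2) there is $\gamma_0$ such that $h_0=h_{\gamma_0}$ is tangent to the identity with non-zero quadratic coefficient. By the lemma we may rescale $\wt H$ so that $\wt h_{\gamma_0}=h_0$. Let $\Gamma_2$ be the normal subgroup of those $\gamma$ for which $h_\gamma=y+O(y^3)$. The group of $2$-jets is solvable and the holonomy group is not, so the image of $\Gamma_2$ is not abelian.

Let $\gamma\in\Gamma_2$ with $h_\gamma\neq\mathrm{id}$. By the lemma, $\wt h_\gamma=y+O(y^3)$. So $h_0\circ h_\gamma$ and $h_0\circ\wt h_\gamma$ have the same non-zero quadratic coefficient. The lemma applied to $\gamma_0\gamma$ then forces $\beta=1$, and $\wt h_\gamma=h_\gamma$. These elements generate $\Gamma_2$, so the equality holds on all of $\Gamma_2$.

For any $\gamma\in\Gamma$, the germ $h_\gamma^{-1}\circ\wt h_\gamma$ is now tangent to the identity and commutes with the image of $\Gamma_2$. The germs tangent to the identity which commute with a given non-trivial one lie in its formal flow, so they commute with each other. Hence $h_\gamma^{-1}\circ\wt h_\gamma=\mathrm{id}$.
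\end{proof}

\subsection{The periods determine the times}

The next statement is an analogue of Liv\v sic's theorem \cite{Li}.

\begin{prop}
With these frames, $\wt\tau_\gamma=\tau_\gamma$ for all $\gamma\in\Gamma$.
\end{prop}

\begin{proof}
The meromorphic germs $c_\gamma=\wt\tau_\gamma-\tau_\gamma$ satisfy $c_{\gamma\gamma'}=c_{\gamma'}+c_\gamma\circ h_{\gamma'}$. Since $c_\ell$ is constant, $c_{v[n]}(y)=c_v(q^ny)$.

Choose $\varepsilon$ so that $y/h_0(y)$ is injective near the disc $|y|\leq\varepsilon$. Let $\sigma$ be its inverse, on a small disc $U$ centred at $1$. Let $v$ be a word with $\mu(v)\in U\setminus\{1\}$. For large $n$ the common holonomy of $v[n]\gamma_0$ has exactly one non-zero fixed point $y_n$ in $|y|<\varepsilon$, and $y_n\to\sigma(\mu(v))\neq0$. If $U$ is small enough, $y_n$ is an $\varepsilon'$-cycle. The corresponding cycle of $\wt X$ can only be $y_n$, so the two periods agree:
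\begin{equation}\label{eq:periods}
c_{\gamma_0}(y_n)+c_v\big(q^nh_0(y_n)\big)=0 .
\end{equation}
Letting $n\to\infty$, we see that $c_v$ has no pole and that $c_v(0)=F(\mu(v))$, where $F=-c_{\gamma_0}\circ\sigma$ is holomorphic on $U\setminus\{1\}$.

These words $v$ generate $\Gamma$. Indeed, the subgroup which they generate contains $\ker\mu$, and a dense subgroup of $\C^*$ is generated by its elements close to $1$. So all the $c_\gamma$ are holomorphic, and $\gamma\mapsto c_\gamma(0)$ is a homomorphism. It factors through $\mu(\Gamma)$ and agrees with $F$ on $\mu(\Gamma)\cap(U\setminus\{1\})$. It therefore extends to a continuous homomorphism $\C^*\to\C$, which is holomorphic because $F$ is. Such a homomorphism vanishes on the unit circle, hence everywhere.

Thus $F=0$ and $c_{\gamma_0}=0$. By (\ref{eq:periods}), $c_v$ vanishes on a sequence of non-zero points tending to $0$. So $c_v=0$ for a set of generators, and the proposition follows.
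\end{proof}

\subsection{Proof of Main Theorem 3}

Return to normalized frames. We have shown that $\wt\rho=g\rho g^{-1}$ for some $g\in G_m$. The leading part of $g$ commutes with that of $\rho$.

Consider the affine action (\ref{eq:action}) of $\Gamma$ on the $z$-line. Near the singular point of index $\lambda_j$, the form $dz$ on $D$ is $x^{-m\lambda_j-1}dx$ times a unit. Hence
$$z=z_j+x^{-m\lambda_j}\cdot(\text{unit}),$$
and $z_j$ is the only fixed point of the local monodromy. Suppose that $\Gamma$ had a common fixed point $z_0$. Then $dz/(z-z_0)$ would be a rational form on $D$, with residues $-m\lambda_j$ at the singular points and positive residues at its other poles. Since $\sum\lambda_j=-1$ by the index theorem \cite{CS}, the sum of its residues would be at least $m>0$. This is impossible.

So two of the generators have distinct fixed points, and the affine map induced by $g$ fixes both. It is therefore the identity. This means that the leading part of $g$ is that of $(y,t)\mapsto(\zeta y,t)$, with $\zeta^m=1$. The homothety of $\C^2$ of ratio $\zeta$ preserves $X_\nu$ and acts in exactly this way on the leading parts of frames. After transforming $\wt X$ by this homothety or by its inverse, we may assume $g\in G_m^+$. Corollary A then gives an analytic conjugacy. \qed

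\begin{rema}\label{rem:sharp}
The marked spectrum does not determine the leading term. Take $\nu=2$, and a quadratic field with the same invariant lines as $X_2$ and with indices $(\lambda_1+1,\lambda_2-1,\lambda_3)$. Its linear holonomy is that of $X_2$. For both fields the two generators have distinct fixed points on the $z$-line, so the leading parts of the monodromies are conjugate. By Corollary A, a conjugate of $\rho$ is realized by a germ with the new leading term. This germ has the same marked spectrum as $X$. It is not even orbitally equivalent to $X$, because its set of indices is different.
\end{rema}

\end{document}
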